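\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}
\def\cO{\mathcal O}\def\p{\mathfrak p}\def\tq{\mathsf t}\def\qq{\mathsf q}
\def\GL{\mathrm{GL}}\def\Kl{\mathrm{Kl}}\def\Ad{\mathrm{Ad}}\def\Cas{\mathrm{Cas}}
\def\ch{\mathrm{ch}}\def\val{\operatorname{val}}\def\St{\mathrm{St}}\def\red{\mathrm{red}}
\newcommand\ip[1]{\langle #1\rangle}

\begin{document}
\title[The optimal Weil bound for $\GL(n)$]{The optimal Weil bound for Kloosterman sums on $\GL(n)$ via mirror symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
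We prove that the Kloosterman sums of $\GL(n)$, for every Weyl element and all moduli $c_1,\dots,c_{n-1}$, are $O((c_1\cdots c_{n-1})^{1-1/n+\varepsilon})$. The exponent is best possible for every $n$. We write a local Kloosterman sum in terms of $p$-adic oscillatory integrals over products of geometric crystals and coefficients of Hall--Littlewood polynomials. The integrals are estimated through the singularities of the quantum cohomology rings of flag varieties, and the coefficients through an inequality between Casimir eigenvalues.
\end{abstract}
\maketitle

\section{Introduction}
Let $n\ge2$. The Kloosterman sums of $\GL(n)$ are the exponential sums on the geometric side of the Kuznetsov formula. We determine the best exponent in a bound that holds for all of them. For $n=2$ this is the classical bound of Weil and Sali\'e. The proof passes through mirror symmetry for the partial flag varieties of $\GL(n)$.

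\subsection{Kloosterman sums}
Let $U$ be the group of upper unitriangular matrices and $U^-$ its transpose. For $m\in(\Z\setminus0)^{n-1}$ put $\psi_m(u)=\exp(2\pi i\sum m_ju_{j,j+1})$. Let $w$ be a signed permutation matrix, let $U_w=U\cap w^{-1}U^-w$, and for positive integers $c_1,\dots,c_{n-1}$ let $c^*=\mathrm{diag}(1/c_{n-1},c_{n-1}/c_{n-2},\dots,c_1)$. The \emph{Kloosterman sum} is
\[
S_w(m,m';c)=\sum \psi_m(u)\psi_{m'}(u'),
\]
the sum being over the classes in $U(\Z)\backslash\GL_n(\Z)/U_w(\Z)$ of the form $uc^*wu'$ with $u\in U(\Q)$ and $u'\in U_w(\Q)$. It is zero by convention if the summand depends on the representative.

By D\k{a}browski--Reeder \cite{DR}, the number of terms is $O((c_1\cdots c_{n-1})^{1+\varepsilon})$. The problem of finding the cancellation goes back to Bump--Friedberg--Goldfeld \cite{BFG}, Friedberg \cite{Fr} and Stevens \cite{Ste}. The case $n=3$ is treated in \cite{BFG,Ste,DF}. For general $n$, power savings for the long element are due to Blomer--Man \cite{BM} and Miao \cite{Mi}. Linn \cite{Li} obtained the exponent $1-1/(4\ell(w))$ for every $w$, a saving of order $n^{-2}$ in general.

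\begin{theorem}\label{main}
There is a constant $C=C(n)$ such that for all $w$ and $c$,
\[
S_w(m,m';c)\ll_{m,m'}C^{\omega(c_1\cdots c_{n-1})}\,(c_1\cdots c_{n-1})^{1-1/n},
\]
where $\omega$ counts prime divisors. For every $n$, the statement becomes false if $1-1/n$ is replaced by a smaller number.
\end{theorem}

The local version, Theorem~\ref{local}, holds over every $p$-adic field and for arbitrary test functions. We do not make the dependence on $m,m'$ explicit. For an individual Weyl element a smaller exponent may be valid.

\subsection{Geometric crystals and arithmetic mirror symmetry}
The Weyl elements that support Kloosterman sums are indexed by parabolic subgroups. So are the geometric crystals of Berenstein--Kazhdan \cite{BK}, which are Rietsch's mirrors \cite{Ri} of the flag varieties. Lam--Templier \cite{LT} identified the character $D$-module of a minuscule crystal with a Kloosterman $D$-module. They proposed that the geometry of a Fano variety should govern the exponential sums of its mirror. Their mirror theorem was extended to all flag varieties by Chow \cite{Ch}.

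Theorem~\ref{main} carries this proposal to arbitrary moduli. Flag varieties that are not minuscule play an essential part. Their quantum cohomology can be nonreduced, and this makes Kloosterman sums larger.

\subsection{Outline of the proof}
A local Kloosterman sum oscillates at several scales. In \S\ref{s:loc} we separate the scales exactly, and each one contributes the crystal of a Levi subgroup. Three estimates are then needed, and each yields the saving $1/n$.

For conductors beyond $p$ we use stationary phase. The required control of the singularities of the superpotential is Theorem~\ref{sing}. At conductor $p$ we need square-root cancellation over the finite field, which is Proposition~\ref{finite}. The remaining factor is a coefficient of a Hall--Littlewood polynomial, whose degree is bounded in Theorem~\ref{HL}. The three are assembled in \S\ref{s:proof}. The analytic lemmas are deferred to \S\ref{s:osc}.

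\subsection{Other related works}
D\k{a}browski--Fisher \cite{DF} applied $p$-adic stationary phase to the sums of $\GL(3)$. The averaging in \S\ref{s:loc} is the method of Howe vectors (see \cite{Ro,Ba}). The resulting formula is in the spirit of the germ expansions of Jacquet--Ye \cite{JY}, and its strata are a form of folded galleries \cite{GL}. Hall--Littlewood polynomials appear for Iwahori-fixed Whittaker functions in Reeder \cite{Re}, and our use of Casimir eigenvalues follows Kostant \cite{Ko1}. The $A_{n-1}$ singularity for the point-hyperplane flag variety appears in Perrin--Smirnov \cite{PS}. Cass--Gu--Zelingher \cite{CGZ} relate Bessel functions of finite groups to Kloosterman sheaves. A nontrivial bound for the long element of any split group is in \cite{CCLY}.

\section{Preliminaries}
\subsection{Notation}
Let $G=\mathrm{PGL}_n$, with diagonal torus $T$, Borel subgroups $B=TU$ and $B^-=TU^-$, roots $R$ and Weyl group $W$. Let $I=\{1,\dots,n-1\}$. We identify weights and coweights with vectors in $\mathbb R^n$ of sum zero, and write $\alpha_i$, $\omega_i$, $\rho$ for the simple roots, the fundamental weights and the half-sum of positive roots. Cocharacters of $T$ are weights of $\mathrm{SL}_n$.

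For $J\subset I$ let $L_J$ be the standard Levi subgroup, with its $R_J$, $W_J$, $\rho_J$, $U_J$, $U_J^-$ and longest element $w_J$. Put $w_0=w_I$. Let $Z_J=\bigcap_{i\in J}\ker\alpha_i$, and let $N_J\subset U$ be the unipotent radical. For $J\subset K$ put
\[
N_J^K=N_J\cap L_K,\qquad d_J^K=\dim N_J^K,\qquad \nu_J^K=2\rho_K-2\rho_J.
\]
The superscript is dropped if $K=I$. The number $\ip{\alpha_i,\nu_J^K}$ is zero for $i\in J$ and positive for $i\in K\setminus J$, and $\ip{\rho,\nu_J^K}$ is the sum of the heights of the roots of $N_J^K$. If $L_J$ has blocks $n_1,\dots,n_k$, with elementary symmetric functions $e_2,e_3$, then
\begin{equation}\label{e3}
d_J=e_2,\qquad 2\ip{\rho,\nu_J}=\tfrac13\Bigl(n^3-\sum n_i^3\Bigr)=ne_2-e_3 .
\end{equation}

Put $\chi(u)=\sum u_{i,i+1}$ on $U$ and $\chi^-(u)=-\sum u_{i+1,i}$ on $U^-$. Let $\dot w$ be the product of blocks $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ along a reduced word of $w$. Then $\chi^-(\dot w_Ju\dot w_J^{-1})=\chi(u)$ for $u\in U_J$. We shall use Steinberg's lemma \cite[Lem.~89]{St}: if $w$ sends every simple root to a positive root or to minus a simple root, then $w=w_K$ for some $K$.

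\subsection{Geometric crystals}\label{s:crystal}
Let $X_J^K\subset N_J^K$ be the open subscheme, defined over $\Z$, on which there is a factorization
\[
\dot w_Jx=u(x)\,\gamma(x)\,\dot w_K\,b(x),\qquad u(x),b(x)\in U_K^-,\quad\gamma(x)\in T.
\]
For $t\in T$ define
\[
f_t(x)=\chi^-(t\,u(x)\,t^{-1})-\chi(x).
\]
This depends on $t$ only through $\alpha_i(t)$, $i\in K$. The variety is a product, and $f_t$ a sum, over the simple factors of $L_K$.

Let $K=I$ and $t\in Z_J$. The map $x\mapsto \dot w_0^{-1}t\gamma(x)\dot w_0b(x)$ identifies $X_J$ with $B^-\cap U\dot w_0^{-1}t\dot w_JU$. It identifies $-f_t$ with the function $u_1\dot w_0^{-1}t\dot w_Ju_2\mapsto\chi(u_1)+\chi(u_2)$. Thus $(X_J,-f_t)$ is a fiber of the geometric crystal with its superpotential \cite[\S6]{LT}. The weight map is $\gamma$, up to a translation and the action of $w_0$. The next lemma is part of Rietsch's description of the critical locus \cite{Ri}.

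\begin{lemma}\label{central}
Over any field, if $t\in Z_J$ and $x\in X_J^K$ is a critical point of $f_t$, then $t\gamma(x)\in Z_K$.
\end{lemma}
\begin{proof}
We may assume $K=I$. Let $e\in\mathfrak g^*$ be equal to $d\chi$ on $\mathrm{Lie}\,U$ and to zero on $\mathrm{Lie}\,B^-$. For $u\in U^-$ and $z\in B^-$ put $\Psi(u\dot w_0z)=\chi^-(u)$. The derivative of $\Psi$ along right translations is $e\circ\Ad(z)$. The function $\Psi(t\dot w_Jv)-\chi(v)$ of $v\in U$ is left $U_J$-invariant and restricts to $f_t$. So if $t\dot w_Jx=u\dot w_0z$ with $x$ critical, then $e\circ\Ad(z)=e$ on $\mathrm{Lie}\,U$. Evaluating on simple root vectors shows that the diagonal part of $z$ is trivial.
\end{proof}

\subsection{The mirror theorem}
Let $Y$ be the variety of flags in $\C^n$ with successive quotients of dimensions $n_1,\dots,n_k$. We use the following consequences of \cite[Thm.~1.2]{Ch}. For the last clause see also \cite{LRYZ}.

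\begin{theorem}[Rietsch, Chow]\label{mirror}
Let $t\in Z_J(\C)$ and $S=\mathrm{Sym}(\mathrm{Lie}\,T)$.
\begin{enumerate}
\item The top cohomology of $(\Omega^\bullet(X_J)\otimes S,\ d-df_t+\gamma^{-1}d\gamma)$ is a free $S$-module of rank $|W/W_J|$.
\item The Jacobian ring of $f_t$ is isomorphic to $QH^*(Y)$, specialized at nonzero quantum parameters. The class of $f_t$ corresponds to $\pm c_1(Y)$.
\end{enumerate}
\end{theorem}

\subsection{Local Kloosterman sums}
Let $F$ be a finite extension of $\Q_p$, with integers $\cO$, maximal ideal $\p=(\varpi)$ and residue field $\F_q$. Let $\psi$ be a character of $F$ that is trivial on $\cO$ but not on $\p^{-1}$. Haar measures give volume one to integral points. Put $F'=F(\varpi^{1/n!})$, with integers $\cO'$, and extend $\val$ and $|\cdot|$ from $F$ to $F'$.

Let $\mathcal W$ be the space of smooth functions on $G(F)$, compactly supported modulo $U^-$, with $\varphi(ug)=\psi(\chi^-(u))\varphi(g)$ for $u\in U^-$. Let $\varphi_0\in\mathcal W$ be equal to $1$ on $G(\cO)$ and supported on $U^-G(\cO)$. For $t\in Z_J(F)$ put
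\[
\Kl(t\dot w_J,\varphi)=\int_{N_J(F)}\varphi(t\dot w_Jv)\,\psi(-\chi(v))\,dv .
\]
The integrand has compact support, because unipotent orbits in the quasi-affine variety $U^-\backslash G$ are closed. Define the coweight $\lambda(t)$ by $\ip{\alpha,\lambda(t)}=\val\alpha(t)$.

\begin{theorem}\label{local}
For each $\varphi\in\mathcal W$ there is a constant $C$ such that
\[
|\Kl(t\dot w_J,\varphi)|\le C\,q^{(1-1/n)\ip{\rho,\lambda(t)}}\qquad\text{for all $J\subset I$ and $t\in Z_J(F)$.}
\]
If $\varphi=\varphi_0$ and $p$ is large in terms of $n$, then $C$ depends only on $n$.
\end{theorem}

Below, ``$p$ large'' always means large in terms of $n$.

\section{Singularities of the superpotential}
Let $J\subsetneq I$ and $t\in Z_J$, and consider a critical point of $f_t$ on $X_J$. Let $\kappa$ be the corank of the Hessian. Eliminating $d_J-\kappa$ nondegenerate variables leaves a \emph{reduced function} of $\kappa$ variables. If $\kappa>0$, let $o$ be the lowest degree of its nonconstant terms. We call the point \emph{mild} if $n\kappa\le e_3$. By \eqref{e3} this means
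\[
(d_J-\kappa)/2\ \ge\ \ip{\rho,\nu_J}/n .
\]

\begin{theorem}\label{sing}
In characteristic zero, and in large characteristic $p$, the function $f_t$ has at most $n!$ critical points. A critical point that is not mild has either $\kappa=1$ and $o\le\max(n,7)$, or $\kappa=2$ and $o=3$. It satisfies
\[
\frac{d_J-\kappa}2\ge\frac{\ip{\rho,\nu_J}}{n+1}\qquad\text{and}\qquad \frac{d_J-\kappa}2+\frac1o\ge\frac{\ip{\rho,\nu_J}}n .
\]
\end{theorem}

These are constructible conditions on the critical scheme in $X_J\times Z_J$ over $\Z$. So it suffices to work over $\C$, where the number of points is bounded by Theorem~\ref{mirror}.

\subsection{The tangent space}
Let $A_i(x)$ be a generic monic polynomial of degree $n_i$, and put
\[
D_0=1,\qquad D_1=A_1,\qquad D_i=A_iD_{i-1}-\qq_{i-1}D_{i-2}.
\]
By \cite{AS,CF}, the ring $QH^*(Y)$ is generated over $\C[\qq]$ by the coefficients of the $A_i$, subject to $D_k=x^n$. Signs have been absorbed in the quantum parameters $\qq_i$. If $a_i$ is the coefficient of $x^{n_i-1}$ in $A_i$, then $c_1(Y)=\pm\sum r_ia_i$, where $r_i=\sum_{j>i}n_j-\sum_{j<i}n_j$ is strictly decreasing.

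Fix a critical point, that is, a solution of $D_k=x^n$. Let $G_i=\partial D_k/\partial A_i$, which is monic of degree $n-n_i$. The $G_i$ have no common root, since $\sum A_i'G_i=nx^{n-1}$ and $G_k=D_{k-1}$ is prime to $D_k$. The corank $\kappa$ is the dimension of the Zariski tangent space
\[
\mathcal T=\Bigl\{(\delta_1,\dots,\delta_k):\ \deg\delta_i<n_i,\ \ \sum\delta_iG_i=0\Bigr\}.
\]
The \emph{leading vector} $(l_i)$ of $\delta\in\mathcal T$ consists of the coefficients of $x^{n_i-1}$ in $\delta_i$. It satisfies
\begin{equation}\label{euler}
\sum l_i=0,\qquad\sum r_il_i=0.
\end{equation}
The first equation is the coefficient of $x^{n-1}$. The second holds because $c_1(Y)=\pm f_t$ and $df_t$ vanishes at the point.

If the leading vector of $\delta$ is zero, then $x\delta\in\mathcal T$. Multiplying by a power of $x$ and using \eqref{euler}, we see that \emph{a nonzero element of $\mathcal T$ has at least three nonzero components}. Hence
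\begin{equation}\label{two}
\kappa\le n-n_{(1)}-n_{(2)},
\end{equation}
where $n_{(1)}\ge n_{(2)}\ge\cdots$ are the blocks in decreasing order. In particular $\kappa=0$ if $k=2$.

\begin{lemma}
If $k\ge4$, every critical point is mild.
\end{lemma}
\begin{proof}
\emph{Case $k=4$.} Expanding $D_4$ gives $\sum(-1)^iA_iG_i=0$. Suppose that $\delta,\delta'\in\mathcal T$ have independent leading vectors. The vector $((-1)^i)$ violates \eqref{euler}, so the matrix with rows $\delta$, $\delta'$, $((-1)^iA_i)$ has rank three. Its vector of signed maximal minors is then a nonzero polynomial multiple of $(G_i)$. This is impossible, since the $i$th minor has degree at most $n-n_i-2$.

So the leading vectors lie on a line. Lowering all the degree bounds by one therefore lowers the dimension of $\mathcal T$ by at most one, and this can be repeated. If $\kappa>0$, there is thus a nonzero $\delta$ with $\deg\delta_i\le n_i-\kappa$ for all $i$. It has three nonzero components, so $\kappa\le n_{(3)}$. Writing the blocks as $a\le b\le c\le d$, we have $e_3\ge b(cd+2ad+ac)\ge bn$.

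\emph{Case $k\ge5$, $n_{(2)}\ge2$.} Put $s=n-n_{(1)}-n_{(2)}$, so that $s-n_{(3)}\ge2$. A product of two numbers $\ge2$ is at least their sum. Therefore
\[
e_3\ge n_{(1)}n_{(2)}s+\tfrac12(n_{(1)}+n_{(2)})\,s\,(s-n_{(3)})\ge(n_{(1)}+n_{(2)})s+s^2=ns,
\]
and \eqref{two} applies.

\emph{Case $k\ge5$, $n_{(2)}=1$.} Let $*$ be the index of a largest block. Reversing the order if necessary, we may assume $*\ge3$. Put $\epsilon_i=r_i-r_*$, and suppose $\kappa=k-2$. Then $\mathcal T$ projects onto the hyperplane $\sum_{i\ne*}\epsilon_i\delta_i=0$. So $\epsilon_1G_i\equiv\epsilon_iG_1\pmod{G_*}$ for all $i$, and consequently $G_1$ is invertible modulo $G_*$. The recursion gives
\[
\qq_2A_1G_3=D_2(A_2G_2-A_1G_1).
\]
Hence $G_*$ divides $D_2(\epsilon_2A_2-\epsilon_1A_1)-\qq_2\epsilon_3A_1$, which has degree exactly three. But $\deg G_*=k-1\ge4$. Thus $\kappa\le u-2$, where $u=k-1$. It remains to see that
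\[
e_3=n_*\tbinom u2+\tbinom u3\ge(n_*+u)(u-2).
\]
The difference increases with $n_*$, and at $n_*=1$ it equals $(u+1)(u-3)(u-4)/6$.
\end{proof}

\subsection{Three blocks}
Let the blocks be $a\le b\le c$, in some order. By \eqref{two}, $\kappa\le a$, so the point is mild if $bc\ge n$. This leaves the four types below. In the last two, points with $\kappa\le1$ are mild.
\[
\begin{array}{c|c|c|c|c}
\text{blocks}&d_J&\ip{\rho,\nu_J}&\kappa&o\\\hline
(1,1,n-2)&2n-3&(n-1)^2&1&\le n\\
(1,2,2)&8&18&1&\le7\\
(2,2,2)&12&32&2&3\\
(2,2,3)&16&50&2&3
\end{array}
\]
The inequalities of Theorem~\ref{sing} can be read off the table. It remains to justify its last column.

\emph{First two rows.} Taking resultants in the recursion gives
\[
D_{k-1}(0)^n=\pm\prod\nolimits_i\qq_i^{\,n_1+\dots+n_i}.
\]
Some $n_i$ equals $1$, so this equation defines a connected \'etale cover of degree $n$ of the torus of quantum parameters. The ring $QH^*(Y)[\qq^{-1}]$ is locally free over this cover, of rank $|W/W_J|/n$. The local Jacobian ring has length $o-1$. Hence $o-1\le n-1$ in the first row, and $o-1\le6$ in the second.

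\emph{Last two rows.} By \eqref{euler} the leading vectors lie on a real line. Since $\kappa=2$, we have $\mathcal T=\{\phi\delta:\deg\phi\le1\}$, where $x\delta$ has a nonzero real leading vector $l$. Put
\[
Z=\delta_1\delta_2A_3+\delta_1\delta_3A_2+\delta_2\delta_3A_1.
\]
It has degree $n-4$, with leading coefficient $-\frac12\sum l_i^2\neq0$. Suppose $o>3$. Then every tangent vector extends to second order. This means that $\phi^2Z$ has the form $\sum\delta_i'G_i$ with $\deg\delta_i'<n_i$, for every $\phi$ of degree at most one.

Homogenize with a variable $y$, and let $\mathcal I=(G_1,G_2,G_3)\subset\C[x,y]$. We have shown that $\mathcal I$ contains $yZ$ times any quadratic form. The relations $\delta,x\delta,x^2\delta$ give $\dim\mathcal I_n\le(n+3)-3$. So a nonzero functional $\Lambda$ on forms of degree $n$ kills $\mathcal I_n$. By Sylvester's theorem, the apolar ideal of $\Lambda$ has two generators, of degrees $g\le g'$ with $g+g'=n+2$.

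This ideal contains $yZ$, so $g\le n-3$. It contains the $G_i$, which are coprime and of degree at most $5$, so $g'\le5$. Hence $g'=5$, and the first generator is $yZ$. But some $G_i$ has degree $4$ and is not divisible by $y$. This contradiction completes the proof of Theorem~\ref{sing}.\qed

\section{Exponential sums over finite fields}
\begin{proposition}\label{finite}
Let $p$ be large, let $\bar\psi$ be a nontrivial character of $\F_q$, and let $t\in Z_J(\F_q)$. Then
\[
\Bigl|\sum_{x\in X_J^K(\F_q)}\bar\psi(f_t(x))\Bigr|\le|W_K/W_J|\;q^{d_J^K/2}.
\]
\end{proposition}
\begin{proof}
We may assume $K=I$. We first show that for $t\in Z_J(\C)$, the twisted de Rham cohomology of $(X_J,-f_t)$ vanishes below the top degree.

Let $\mathfrak n=\mathrm{Lie}\,U$, let $\mathfrak n^-=\mathrm{Lie}\,U^-$, and let $\mathcal Z$ be the center of $\mathcal U(\mathfrak g)$. Consider a $\mathfrak g$-module on which $\xi-d\chi(\xi)$ is locally nilpotent for all $\xi\in\mathfrak n$. By Kostant and Skryabin \cite{Ko2,Sk} it has the form $Q\otimes_{\mathcal Z}E$, where $Q=\mathcal U(\mathfrak g)\otimes_{\mathcal U(\mathfrak n)}\C_{d\chi}$. For the Kazhdan filtration, $\mathrm{gr}\,Q$ is the positively graded ring $\C[d\chi+\mathfrak n^\perp]$. A basis of $\mathfrak n^-$ and the basic invariants form a homogeneous system of parameters in it. So $Q$ is free over $\mathcal U(\mathfrak n^-)\otimes\mathcal Z$, and every such module is free over $\mathcal U(\mathfrak n^-)$. The same holds for $-d\chi$.

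Push forward the exponential $D$-module $e^{\chi(u_1)+\chi(u_2)}$ along the affine embedding $U\dot w_0^{-1}t\dot w_JU\to G$. The preceding paragraph applies to its global sections, with $\mathfrak g$ acting by left translation. Restriction to $B^-\times U$ inverts a left $U^-$-invariant function, so the restricted module is flat over $\mathcal U(\mathfrak n^-)$. It is the exterior product of $e^\chi$ on $U$ with the direct image of $e^{-f_t}$ under $X_J\to B^-$. Direct image along $B^-\to T$ is $\mathfrak n^-$-homology. Hence $\gamma_+e^{-f_t}$ is concentrated in degree zero.

The complex in Theorem~\ref{mirror}(1) is the Mellin transform of $\gamma_+e^{-f_t}$. It is therefore a free resolution of a free $S$-module. Specializing at the origin, the twisted de Rham cohomology lies in degree $d_J$ and has dimension $|W/W_J|$.

The passage to characteristic $p$ is standard; compare \cite{Ka}. The complexes $Rf_{t!}\overline{\Q}_\ell$ form a constructible complex on $Z_J\times\mathbb A^1$. After inverting an integer, stratify $Z_J$ by smooth connected schemes, over each of which its cohomology sheaves are lisse on and off a finite \'etale divisor. By Abhyankar's lemma they are tame. The total dimension $v_i$ of the vanishing cycles of ${}^p\!H^i(Rf_{t!}\overline{\Q}_\ell)$ is then constant on each stratum.

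At a complex point, $v_i$ is the dimension of the twisted de Rham cohomology in degree $2d_J-i$. At a point of characteristic $p$, tameness and the Euler--Poincar\'e formula give $v_i=\dim H^i_c(X_J,f_t^*\mathcal L_{\bar\psi})$. So this group vanishes for $i\ne d_J$, and has dimension $|W/W_J|$ for $i=d_J$. Deligne's theorem \cite{De} gives the bound.
\end{proof}

\section{An inequality for Hall--Littlewood polynomials}
Let $\mathcal S(h)=\sum_{w\in W}w\bigl(h/\prod_{\beta>0}(1-e^{-\beta})\bigr)$. Thus $\mathcal S(e^\eta)$ is zero if $\eta+\rho$ is singular. Otherwise it is, up to sign, the irreducible character $\ch_\xi$ with $\xi+\rho\in W(\eta+\rho)$. For a dominant weight $\mu$ of $\mathrm{SL}_n$ with stabilizer $W_J$, put
\[
H_\mu(\tq)=\mathcal S\Bigl(e^{\mu-\nu_J}\prod_{\beta\in R^+\setminus R_J}(1-\tq e^\beta)\Bigr)=(-\tq)^{d_J}P_\mu(\tq^{-1}),
\]
where $P_\mu$ is the Hall--Littlewood polynomial. Write $\Cas(\xi)=|\xi+\rho|^2-|\rho|^2$, and let $\le$ denote the dominance order on real weights.

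\begin{theorem}\label{HL}
Suppose $\mu\le2\tau\rho$ with $0<\tau\le1$. If $\tq^j\ch_\xi$ occurs in $H_\mu$, then
\begin{enumerate}
\item $\ip{\xi,\omega_i}\le\tau j$ for all $i\in I$;
\item $\Cas(\xi)\le2\tau\bigl(nj-\ip{\rho,\nu_J-\mu}\bigr)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Consider the polytope of dominant $W_J$-invariant vectors $\mu'\le2\tau\rho$. If $\ip{2\tau\rho-\mu',\omega_i}=0$, then $\ip{2\tau\rho-\mu',\alpha_i}\le0$, so $\ip{\mu',\alpha_i}>0$. Hence at a vertex, exactly one of $\ip{\mu',\alpha_i}$ and $\ip{2\tau\rho-\mu',\omega_i}$ vanishes for each $i$. The vertices are therefore of the form $\tau\nu_K$ with $K\supset J$.

(1) There is a set $\Sigma\subset R^+\setminus R_J$ of $j$ roots, with complement $\Sigma'$, such that
\[
\mu+\rho-\sum\nolimits_{\beta\in\Sigma'}\beta\ \in\ W(\xi+\rho).
\]
Choose $\zeta\in W\omega_i$ whose pairing with this vector is $\ip{\xi+\rho,\omega_i}$. Let $\Pi$ be the set of $\beta\in R^+\setminus R_J$ with $\ip{\beta,\zeta}=1$. Checking on vertices gives $\ip{\mu,\zeta}\le\tau|\Pi|$. We have $\rho-\sum_{\Sigma'}\beta=\frac12\sum_{\beta>0}\pm\beta$, with minus signs on $\Sigma'$. Its pairing with $\zeta$ is thus at most $\ip{\rho,\omega_i}-|\Pi\setminus\Sigma|$. Therefore
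\[
\ip{\xi,\omega_i}\le\tau|\Pi|-|\Pi\setminus\Sigma|\le\tau|\Pi\cap\Sigma|\le\tau j.
\]

(2) We use induction on $n$. The case $\mu=0$ is trivial, as $H_0=1$. Since $\Cas(\xi)\ge0$, we may assume that $\tau$ is minimal. Then $\ip{2\tau\rho-\mu,\omega_a}=0$ for some $a$, and $a\notin J$ by the first paragraph. Put $K=I\setminus\{a\}$, $b=n-a$ and $\nu=\nu_K=n\omega_a$. We have an orthogonal decomposition
\[
\mu=\tau\nu+\mu_1+\mu_2,
\]
where $\mu_1,\mu_2$ are dominant weights of $\mathrm{SL}_a,\mathrm{SL}_b$ that satisfy the hypothesis with the same $\tau$. Symmetrizing first over $W_K$ gives
\[
H_\mu=\mathcal S\Bigl(e^{(\tau-1)\nu}H_{\mu_1}H_{\mu_2}\prod_{\beta\in R^+\setminus R_K}(1-\tq e^\beta)\Bigr).
\]
Here a character $\ch_{\xi_1}\ch_{\xi_2}$ may be replaced by $e^{\xi_1+\xi_2}$, because the other factors are $W_K$-invariant. So $j=j_0+j_1+j_2$, where $\tq^{j_k}\ch_{\xi_k}$ occurs in $H_{\mu_k}$ and
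\[
\tau\nu+\xi_1+\xi_2+(\rho-\nu+\sigma)\in W(\xi+\rho)
\]
for a sum $\sigma$ of $j_0$ distinct roots in $R^+\setminus R_K$.

The vector $\rho-\nu+\sigma$ is a weight of the representation with highest weight $\rho$, so its length is at most $|\rho|$. Also $|\nu|^2=2\ip{\rho,\nu}$ and $\ip{\nu,\sigma}=nj_0$. Expanding the square yields
\[
\Cas(\xi)\le2\tau\bigl(nj_0-(1-\tau)\ip{\rho,\nu}\bigr)+\sum_{k=1,2}\bigl(\Cas(\xi_k)+2\ip{\xi_k,\sigma}\bigr).
\]
The first $a$ coordinates of $\sigma$ lie in $[0,b]$. By (1), the positive coordinates of $\xi_1$ have sum at most $\tau j_1$. So $\ip{\xi_1,\sigma}\le b\tau j_1$, and likewise $\ip{\xi_2,\sigma}\le a\tau j_2$. By induction,
\[
\Cas(\xi_1)+\Cas(\xi_2)\le2\tau\bigl(aj_1+bj_2-\ip{\rho,\nu_J^K-\mu_1-\mu_2}\bigr).
\]
Adding these estimates gives (2), since $\nu_J-\mu=(1-\tau)\nu+\nu_J^K-\mu_1-\mu_2$.
\end{proof}

Let $h_\mu(\tq)$ be the coefficient of the trivial character in $H_\mu$.

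\begin{corollary}\label{HLcor}
We have $|h_\mu(q^{-1})|\le2^{d_J}q^{-\ip{\rho,\nu_J-\mu}/n}$.
\end{corollary}
\begin{proof}
If $h_\mu\ne0$, then $\mu\le\nu_J\le2\rho$. Apply (2) with $\tau=1$ and $\xi=0$.
\end{proof}

\section{Kloosterman sums of depth zero}
Let $y=\rho(\varpi)^{-1}$ and $\mathcal K=yG(\cO)y^{-1}$, and let $\bar\psi(a)=\psi(a/\varpi)$ on $\F_q$. Define the truncated sum
\[
\Kl^0(t\dot w_M,\varphi)=\int_{N_M\cap\mathcal K}\varphi(t\dot w_Mv)\,\psi(-\chi(v))\,dv .
\]
For $t\in Z_M(F)$ put $\mu=\nu_M-\lambda(t)$, and write $t=(\nu_M-\mu)(\varpi)\,t^\circ$ with $t^\circ\in Z_M(\cO)$.

\begin{proposition}\label{tame}
The sum $\Kl^0(t\dot w_M,\varphi_0)$ vanishes unless $\mu$ is dominant. If $\mu$ is dominant with stabilizer $W_K$, then
\[
\Kl^0(t\dot w_M,\varphi_0)=q^{\ip{\rho,\lambda(t)}}\;h_\mu(q^{-1})\;q^{-d_M^K}\sum_{x\in X_M^K(\F_q)}\bar\psi(f_{t^\circ}(x)).
\]
In particular, for $p$ large it is $O_n(q^{(1-1/n)\ip{\rho,\lambda(t)}})$.
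\end{proposition}
\begin{proof}
Let $\pi$ be the unitary unramified principal series with Satake parameter $\vartheta\in\mathrm{SU}(n)$. Let $v_0$ be a spherical vector, and let $\ell$ be the $(U^-,\psi\circ\chi^-)$-Whittaker functional with $\ell(v_0)=1$. Put $\varphi_\vartheta(g)=\ell(gv_0)$. Shintani's formula \cite{Sh} gives $\varphi_0=\int\varphi_\vartheta\,d\vartheta$ for the Haar probability measure.

Let $G^+=\ker(G(\cO)\to G(\F_q))$, and put
\[
\mathbf v=y^{-1}\int_{U\cap\mathcal K}\psi(-\chi(u))\,uv_0\,du,\qquad\ell'=\ell\circ y^{-1}.
\]
By the Iwahori factorization, $\mathbf v$ lies in $\pi^{G^+}=\mathrm{Ind}_{B(\F_q)}^{G(\F_q)}1$. It is a $(U,\bar\psi\circ\chi)$-eigenvector, so it lies on the Whittaker line of the Steinberg constituent $\St$. Since $\rho+w_M\rho=\nu_M$,
\[
\mathrm{vol}(U_M\cap\mathcal K)\,\Kl^0(t\dot w_M,\varphi_\vartheta)=\ell'\bigl(\mu(\varpi)^{-1}t^\circ\dot w_M\mathbf v\bigr).
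\]
The case $M=I$ gives $\ell'(\dot w_0\mathbf v)=\mathrm{vol}(U\cap\mathcal K)$.

If $\ip{\alpha_i,\mu}<0$, the argument of $\ell'$ is fixed by $U_{-\alpha_i}(\cO)$. This group acts on $\ell'$ by a nontrivial character, so the value is zero. If $\mu$ is dominant, the argument is fixed by $B\cap G^+$. Averaging it over $U^-(\cO)$ against the character of $\ell'$ projects it orthogonally onto $\C\dot w_0\mathbf v$. Rescaling $\mathbf v$ to a unit vector, we get
\begin{equation}\label{mc}
\Kl^0(t\dot w_M,\varphi_\vartheta)=q^{\ip{\rho,\nu_M}}\bigl(E_\mu\,t^\circ\dot w_M\mathbf v,\ \dot w_0\mathbf v\bigr),
\end{equation}
where $E_\mu\in\mathrm{End}(\St)$ is the compression of $\pi(\mu(\varpi)^{-1})$.

The operator $E_\mu$ commutes with $L_K(\F_q)$, factors through the $N_K^-$-coinvariants, and lands in the $N_K$-invariants. Both spaces are the Steinberg representation of $L_K(\F_q)$. So $E_\mu$ lies on a line that depends only on $K$ and $q$.

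To find the scalar, take a unit Borel-fixed vector $\mathbf u\in\St$. The finite Hecke algebra acts on it by the sign character. Macdonald's formula (see \cite{NR}) for the Hecke algebra with parameter $q^{-1}$, transported by $T_s\mapsto-q^{-1}T_s$, gives
\[
(E_\mu\mathbf u,\mathbf u)=q^{-\ip{\rho,\mu}}\,\frac{W_K(q)}{W(q)}\,P_\mu(q)(\vartheta^{\pm1}).
\]
Here $W(q)$ and $W_K(q)$ are Poincar\'e polynomials, and the sign is a matter of convention.

The function $g\mapsto(E_\mu g\mathbf v,\dot w_0\mathbf v)$ on $L_K(\F_q)$ is a matrix coefficient of its Steinberg representation between two Whittaker vectors. It is thus proportional to $(g\mathbf v_K,\dot w_K\mathbf v_K)$. Here $\mathbf v_K$ is the unit vector along $\sum_{u\in U_K(\F_q)}\bar\psi(-\chi(u))[uB^-]$, in the space of functions on flags of $L_K$. Summing over the flags in the support of both vectors gives
\[
(t^\circ\dot w_M\mathbf v_K,\dot w_K\mathbf v_K)=q^{-d_M^K}\sum_{x\in X_M^K(\F_q)}\bar\psi(f_{t^\circ}(x)).
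\]

Integrating \eqref{mc} over $\vartheta$ now proves the formula up to a factor that depends only on $K$ and $q$. Take $M=K$ and $t=1$, so that $\mu=\nu_K$. The integrand of $\Kl^0$ is then the indicator function of $N_K(\cO)$, and $h_{\nu_K}=1$. So the factor is $1$.

Finally, $\lambda(t)=(\nu_K-\mu)+\nu_M^K$, and $d_M^K/2\ge\ip{\rho,\nu_M^K}/n$ by \eqref{e3}. The bound follows from Corollary~\ref{HLcor} and Proposition~\ref{finite}.
\end{proof}

\section{Localization to products of geometric crystals}\label{s:loc}
\subsection{Positions}
For real $\sigma$ and $r>0$, let $G_{\sigma,r}\subset G(F)$ be the image of the group of matrices $1+\Xi$ with $\val\Xi_{ij}\ge r-\sigma(j-i)$. Let $G_{\sigma,+}=\bigcup_{r>0}G_{\sigma,r}$. Let $U_\sigma\subset U(F)$ be defined by the same inequalities with $r=0$. At $\sigma=1$ this group is $U\cap\mathcal K$.

Call $\sigma$ \emph{generic} if $k\sigma\notin\Z$ for $0<k<n$. Then $G_{\sigma,+}$ is the pro-unipotent radical of an Iwahori subgroup, and it is constant on each interval of generic numbers. Every $g\in G(F)$ lies in some $U^-t'\dot wG_{\sigma,+}$. The pair $(\lambda(t'),w)$ is uniquely determined, and we call it the \emph{position} of $g$ at $\sigma$. We write $w=w(g,\sigma)$. The position is \emph{good} if $w=w_K$ for some $K$ and $\ip{\alpha_i,\lambda(t')}=0$ for $i\in K$.

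The Iwahori factorization shows that $w(g,\sigma)\in W_K$ if and only if $g\in U^-L_K(N_K\cap G_{\sigma,+})$. This has two consequences.
\begin{itemize}
\item[(P1)] If $w(g,\sigma)\in W_K$, then the same holds for all larger generic $\sigma$.
\item[(P2)] For $l\in L_K$ and $v\in N_K$, we have $w(lv,\sigma)\in W_K$ if and only if $v\in G_{\sigma,+}$. In that case $lv$ and $l$ have the same position.
\end{itemize}

Fix $\varphi\in\mathcal W$ and $t\in Z_J(F)$. Choose an integer $\sigma_*\ge1$ such that $\varphi$ is right invariant under $B^-\cap G_{\sigma,\sigma-1}$ for all $\sigma>\sigma_*$. For $\varphi_0$ we take $\sigma_*=1$.

\begin{lemma}\label{good}
The integral $\Kl(t\dot w_J,\varphi)$ is unchanged if it is restricted to those $v$ for which $t\dot w_Jv$ has good position at every generic $\sigma>\sigma_*$.
\end{lemma}
\begin{proof}
Fix such a $\sigma$ and put $H=G_{\sigma,\sigma-1}$. The formula $\theta(1+\Xi)=\psi(\sum\Xi_{i,i+1})$ defines a character of $H$, invariant under conjugation by $G_{\sigma,+}$. Since $H=(U\cap H)(B^-\cap H)$, the function
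\[
\varphi_\theta(g)=\int_{U\cap H}\varphi(gu)\,\theta(u)^{-1}du
\]
transforms by $\theta$ under right translation by $H$.

Suppose that $\varphi_\theta$ is nonzero somewhere on $U^-t'\dot wG_{\sigma,+}$. Then $\theta$ agrees with $\psi\circ\chi^-\circ\Ad(t'\dot w)$ on $U_\alpha\cap H$ whenever $w\alpha<0$. For a simple root $\alpha$ this group is $\p^{-1}$, and $\theta$ restricts to $\psi$. So in that case $w\alpha$ is minus a simple root, whose value on $t'$ is a unit. By Steinberg's lemma the position is good.

Now view $\Kl$ as an integral over $U_J\backslash U$, and pick one $\sigma$ in each interval of generic numbers above $\sigma_*$. For large $\sigma$ the position of $t\dot w_Jv$ is $(\lambda(t),w_J)$, which is good. Sort the excluded $v$ by the largest chosen $\sigma$ at which the position is bad. Each class is stable under the corresponding $U\cap H$, because this group lies in $G_{\sigma',+}$ for all $\sigma'\ge\sigma$. On that class we may replace $\varphi$ by a multiple of $\varphi_\theta$, which vanishes there.
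\end{proof}

\subsection{Paths}
By (P1), each remaining $v$ determines a chain $J=J_0\subsetneq\dots\subsetneq J_m=M$ and nongeneric numbers $\sigma_1>\dots>\sigma_m>\sigma_{m+1}=\sigma_*$. They are defined by $w(t\dot w_Jv,\sigma)=w_{J_j}$ for $\sigma_{j+1}<\sigma<\sigma_j$, where $\sigma_0=\infty$. We call these data the \emph{path} of $v$. Put
\[
s_j=\varpi^{-\sigma_j}\in F',\qquad\nu_j=\nu_{J_{j-1}}^{J_j},\qquad X_j=X_{J_{j-1}}^{J_j}.
\]

\begin{lemma}\label{fold}
Let $J\subsetneq K$ and $x\in N_J^K(F)$. Let $\sigma'$ be nongeneric, $s=\varpi^{-\sigma'}$ and $\bar x=\Ad\rho(s)^{-1}x$. The following are equivalent:
\begin{enumerate}
\item $w(\dot w_Jx,\sigma)$ equals $w_J$ for $\sigma$ just above $\sigma'$, and $w_K$ for $\sigma$ just below $\sigma'$;
\item $\bar x\in X_J^K(\cO')$.
\end{enumerate}
In that case $\gamma(x)=\nu_J^K(s)\gamma(\bar x)$, and $b(x)\in G_{\sigma,+}$ for all $\sigma<\sigma'$.
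\end{lemma}
\begin{proof}
On $X_J^K$, conjugating the factorization gives the formula for $\gamma$, together with
\begin{equation}\label{scale}
b(x)=\Ad\rho(s)\,b(\bar x),\qquad u(x)=\Ad(w_J\rho)(s)\,u(\bar x).
\end{equation}
So (2) implies everything else. Assume (1). By (P2), $\bar x$ is integral. The second condition and the Iwahori factorization show that $x\in X_J^K(F)$, with $b(x)\in G_{\sigma,+}$ for $\sigma$ just below $\sigma'$. Hence $b(\bar x)$ is integral. Then $u(\bar x)\gamma(\bar x)\in B^-(\cO')$, which is (2).
\end{proof}

Write $v=v_1\cdots v_mv'$ with $v_j\in N_{J_{j-1}}^{J_j}$ and $v'\in N_M$. Starting from $b_0=1$ and $t_0=t$, put
\begin{equation}\label{coords}
x_j=b_{j-1}v_jb_{j-1}^{-1},\qquad b_j=b(x_j)b_{j-1},\qquad t_j=t_{j-1}\gamma(x_j).
\end{equation}
This change of variables preserves the measure. With $u_j=t_{j-1}u(x_j)t_{j-1}^{-1}$, induction gives
\[
t\dot w_Jv_1\cdots v_j=u_1\cdots u_j\,t_j\,\dot w_{J_j}\,b_j .
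\]
Apply (P2) and Lemma~\ref{fold} for $j=1,\dots,m$ in turn. We find that $v$ has the given path if and only if
\begin{equation}\label{domain}
\bar x_j:=\Ad\rho(s_j)^{-1}x_j\in X_j(\cO')\ \text{ for all $j$},\qquad\text{and}\qquad v'\in U_{\sigma_*}.
\end{equation}
Its position on $(\sigma_{j+1},\sigma_j)$ is then $(\lambda(t_j),w_{J_j})$, where
\begin{equation}\label{lambda}
\lambda(t_j)=\lambda(t)-\sigma_1\nu_1-\dots-\sigma_j\nu_j .
\end{equation}
Goodness says that $\ip{\alpha_i,\lambda(t_j)}=0$ for $i\in J_j$. This is a condition on the path alone, and it determines the $\sigma_j$ from the chain. So there are $O_n(1)$ good paths. We have proved the first part of the following statement.

\begin{proposition}\label{decomp}
The sum $\Kl(t\dot w_J,\varphi)$ is the sum over good paths of
\begin{equation}\label{path}
\int\psi(\Phi)\,\mathcal A\;dx_1\cdots dx_m,\qquad\mathcal A=\int\varphi(t_m\dot w_Mb_mv')\,\psi(-\chi(v'))\,dv',
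\end{equation}
with domain \eqref{domain} and phase $\Phi=\sum_j(\chi^-(u_j)-\chi(v_j))$. Put $z=t\prod\nu_j(s_j)$ and $\varepsilon_j=s_{j+1}/s_j$ for $j<m$. Then
\[
\Phi=\sum\nolimits_js_j\Phi_j(\bar x_1,\dots,\bar x_j),
\]
where $\Phi_j$ is a regular function with coefficients in $\Z[\varepsilon,\alpha_i(z)^{\pm1}:i\in M]$. At $\varepsilon=0$,
\[
\Phi_j=f_{z_j}(\bar x_j),\qquad z_j=z\gamma(\bar x_1)\cdots\gamma(\bar x_{j-1}).
\]
\end{proposition}
\begin{proof}
We have $w_{J_{j-1}}\rho=\nu_j+w_{J_j}\rho$, and $\nu_k$ is central in $L_{J_j}$ for $k>j$. So \eqref{scale} gives $\chi^-(u_j)=s_j\chi^-(z_ju(\bar x_j)z_j^{-1})$. Also $\chi(v_j)=s_j\chi(\tilde b^{-1}\bar x_j\tilde b)$, where $\tilde b$ is the product of the elements $\Ad\rho(s_k/s_j)\,b(\bar x_k)$ for $k<j$. This product is polynomial in $\varepsilon$ and equals $1$ at $\varepsilon=0$.
\end{proof}

Call $(\bar x_1,\dots,\bar x_m)$ a \emph{critical chain} if each $\bar x_j$ is a critical point of $f_{z_j}$. We have $z\in Z_J$, so Lemma~\ref{central} gives $z_{j+1}\in Z_{J_j}$ along a critical chain, for every $j\le m$. Theorem~\ref{sing} therefore applies at every step. In particular there are $O_n(1)$ critical chains.

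\section{Proof of the main theorem}\label{s:proof}
\subsection{Large primes}\label{s:large}
Let $p$ be large and $\varphi=\varphi_0$, and fix a good path. The $\alpha_i(z)$, $i\in M$, are units, and $|\varepsilon_j|<1$.

Conjugation by $b_m\in G_{1,+}\cap G(\cO)$ preserves $N_M\cap\mathcal K$ and its character. So does conjugation by $T(1+\p)$. Hence $\mathcal A=\Kl^0(t_m\dot w_M,\varphi_0)$, and this depends only on the reduction of $(\bar x_j)$ modulo the maximal ideal of $\cO'$.

Split the domain into the fibers of this reduction. In matrix coordinates each fiber is a box as in \S\ref{s:osc}. A coordinate of $x_j$ of height $h$ has scale $\eta=s_j^h$, and condition \eqref{H} holds for it with the constant $s_j$. Note that
\[
\prod|\eta_k|=q^{\sum_j\sigma_j\ip{\rho,\nu_j}}.
\]
The functions $\Theta_k$ of \S\ref{s:osc} reduce to the partial derivatives of the $f_{z_j}$ with respect to $\bar x_j$. Since $|s_j|>q$, Lemma~\ref{morse}(1) shows that only the boxes over critical chains contribute. On such a box, $t_m\in Z_M\,T(1+\p)$. So Proposition~\ref{tame} gives $\mathcal A\ll_nq^{(1-1/n)\ip{\rho,\lambda(t_m)}}$. By \eqref{lambda} it remains to show that
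\begin{equation}\label{goal}
\int_{\rm box}\psi(\Phi)\ \ll_n\ \prod_k|\eta_k|\ \prod_j|s_j|^{-\ip{\rho,\nu_j}/n}.
\end{equation}

Let $\varrho_j$ be the rank of the Hessian of $f_{z_j}$ over the residue field. A symmetric matrix has a nonsingular principal submatrix whose size is its rank. Choose such a set of $\varrho_j$ coordinates of $x_j$ for each $j$, and let $S$ be their union. The Jacobian matrix of $(\Theta_k)_{k\in S}$ reduces to an invertible block triangular matrix. So Lemma~\ref{morse}(2), with $\delta=1$, saves the factor $\prod|s_j|^{-\varrho_j/2}$.

If $J_j\ne I$, every simple factor of $L_{J_j}$ has size at most $n-1$. Mildness, or else the first inequality of Theorem~\ref{sing}, applied to each factor gives $\varrho_j/2\ge\ip{\rho,\nu_j}/n$. This proves \eqref{goal}, unless $J_m=I$ and $\bar x_m$ is not mild.

In that case, freeze the coordinates of $x_1,\dots,x_{m-1}$ that are not in $S$. The function $\Phi^{\red}$ then depends on $\kappa\le2$ coordinates of $x_m$. By Lemma~\ref{morse}(3), $(\Phi^{\red}-\Phi^{\red}(0))/s_m$ is an integral power series.

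Over the residue field, the equations $\Theta_k=0$ for the levels $j<m$ do not involve $\bar x_m$, so their solution is constant. The derivatives of this series therefore reduce to those of the reduced function of $f_{z_m}$. Lemma~\ref{vdc} saves the further factor $|s_m|^{-1/o}$. The second inequality of Theorem~\ref{sing} now gives \eqref{goal}.

\subsection{A fixed local field}
Let $F$ and $\varphi$ be arbitrary. If Theorem~\ref{local} fails, there is a sequence of elements $t$ and good paths for which the ratio of \eqref{path} to the claimed bound tends to infinity. After passing to a subsequence, the chain and the classes $\sigma_j\bmod\Z$ are constant. We may also assume that each gap $\sigma_j-\sigma_{j+1}$, $1\le j\le m$, is constant or tends to infinity.

Delete from the chain each $J_j$ with constant gap, and renumber. The coordinates \eqref{coords} and the formulas for $\Phi$ are algebraic identities, so they hold for the shorter chain. Each new coordinate $x_j$ replaces a group of old ones, which are recovered from it by \eqref{coords}. This is an isomorphism between open subvarieties, and it commutes with $\Ad\rho(s)$. So the domain becomes
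\[
\bar x_j\in C_j,\qquad b_mv'b_m^{-1}\in C',
\]
for \emph{fixed} compact open sets $C_j\subset X_j(F')$ and $C'\subset N_M(F)$. Moreover $\varepsilon\to0$, $|s_j|\to\infty$, and $b_m\to1$ uniformly.

Eventually, then, $\mathcal A=\int_{C'}\varphi(t_m\dot w_Mv)\psi(-\chi(v))\,dv$. This is a fixed smooth compactly supported function of $t_m=z\prod\gamma(\bar x_j)$. We may therefore assume that $z$ converges, and so $\lambda(t)=\sum\sigma_j\nu_j+O(1)$. It suffices to prove \eqref{goal}, with a constant independent of the term of the sequence, on a fixed finite partition into boxes on which $\mathcal A$ is constant.

Along the sequence, the $\Theta_k$ converge analytically to the partial derivatives of the limiting functions $f_{z_j}$. These have finitely many critical chains. Near any point of $\prod C_j$, condition \eqref{H} holds uniformly after multiplying the $\eta_k$ and $s_j$ by constants.

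At a critical chain, choose $S$ as in \S\ref{s:large}, using Theorem~\ref{sing} in characteristic zero. For a fixed small $\delta$, Lemma~\ref{morse}(2) applies to all late terms of the sequence. This gives \eqref{goal} unless $J_m=I$ and $\bar x_m$ is not mild.

In that case, the derivatives of $\Phi^{\red}/s_m$ in the last $\kappa$ variables converge on a fixed polydisc. At the critical chain their limits are those of the reduced function. So in some $F$-rational direction, the $o$th derivative is bounded below on a fixed smaller box. On each line in that direction we apply the van der Corput lemma \cite{Cl}: if a power series $g$ converges on $\cO$ and $|g^{(o)}|\ge1$ there, then $\int_\cO\psi(sg)\ll|s|^{-1/o}$, with a constant depending only on $F$, $o$ and the Gauss norm of $g-g(0)$. This gives \eqref{goal} again.

On the complement of these finitely many boxes, $\max_k|\Theta_k|$ is bounded below. Subdividing it and applying Lemma~\ref{morse}(1), we see that it eventually contributes zero. This contradiction proves Theorem~\ref{local}.\qed

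\subsection{Proof of Theorem~\ref{main}}
By strong approximation for $U$, the sum $S_w(m,m';c)$ is a product of local sums. Multiply on the left by $\dot w_0^{-1}$. Then conjugate the two characters to $\psi\circ\chi^-$ and $\psi\circ(-\chi)$ by elements of $T(\Q)$. If the sum is well defined, Steinberg's lemma shows that $c^*w$ becomes $t\dot w_J$ with $t\in Z_J(\Q)$.

If $p$ divides no $m_im_i'$, the local factor is $\Kl(t\dot w_J,\varphi_0)$, and $\lambda(t)=\sum\val_p(c_i)\alpha_i$. Thus $p^{\ip{\rho,\lambda(t)}}$ is the $p$-part of $c_1\cdots c_{n-1}$. The factor equals $1$ if $p$ also divides no $c_i$. At the remaining primes the factor is $\Kl(t\dot w_J,\varphi)$ for a fixed $\varphi\in\mathcal W$, and $\lambda(t)$ changes by a bounded amount. The bound follows from Theorem~\ref{local}.

For optimality, take the Weyl element with blocks $(1,n-1)$, all $m_i,m_i'=\pm1$, and the moduli $c,c^2,\dots,c^{n-1}$ in the admissible order. By Friedberg \cite[Thm.~B]{Fr}, for a suitable choice of signs the sum equals
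\[
c^{(n-1)(n-2)/2}\sum_{x_1\cdots x_n\equiv1\ (c)}e^{2\pi i(x_1+\dots+x_n)/c}.
\]
Let $c=p^{2l}$ for an odd prime $p\equiv-1\pmod n$. Summing over each class modulo $p^l$, the inner sum becomes $c^{(n-1)/2}\sum_{x^n\equiv1}e^{2\pi inx/c}$. The only possible solutions are $x=\pm1$, so this is $\gg c^{(n-1)/2}$ as $l\to\infty$. The total is $\gg c^{(n-1)^2/2}=(c^{n(n-1)/2})^{1-1/n}$.\qed

\section{Background on $p$-adic oscillatory integrals}\label{s:osc}
The arguments of this section are classical; compare \cite{DF}. We give proofs because we need fractional scales and constants that do not depend on $p$.

Let $x_k$ be the coordinates on $F^N$, and put $y_k=(x_k-x_k^0)/\eta_k$ with $x_k^0\in F'$ and $\eta_k\in F'^\times$. A \emph{box} is a set of $F$-points given by strict upper bounds on the $|y_k|$. Integrals are taken with respect to $dx$. Let $\Phi$ be a power series in $y$ whose Taylor expansions in $x$ at $F$-points have coefficients in $F$. Assume that there are $s_k\in F'^\times$ such that
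\begin{equation}\label{H}
\text{each monomial of $\Phi$ divisible by $y_k$ has coefficient in $s_k\cO'$.}
\end{equation}
Then $\Theta_k=s_k^{-1}\partial\Phi/\partial y_k$ is an integral power series.

\begin{lemma}\label{morse}
Let $0<\delta\le|4|$.
\begin{enumerate}
\item If $|\Theta_k(0)|\ge\delta$ and $|s_k|>q\delta^{-2}$ for some $k$, then $\int_{|y|<\delta}\psi(\Phi)=0$.
\item Let $S$ be a set of indices, and write $y=(y',y'')$ with $y'=(y_k)_{k\in S}$. Suppose that $|\det(\partial_l\Theta_k(0))_{k,l\in S}|\ge\delta$ and that $|\Theta_k(0)|<\delta^4$ for $k\in S$. For $|y''|<\delta^4$, the function $\Phi(\cdot,y'')$ has a unique critical point with $|y'|<\delta^3$. Let $\Phi^{\red}(y'')$ be the critical value. Then
\[
\int_{|y'|<\delta^3}\psi(\Phi)\,dx'=\Gamma\,\psi(\Phi^{\red}(y'')),\qquad|\Gamma|\le\delta^{-1/2}\prod_{k\in S}|\eta_k||s_k|^{-1/2},
\]
with $\Gamma$ independent of $y''$.
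\item If moreover $\delta=1$ and $s_k=s$ for all $k\notin S$, then $(\Phi^{\red}-\Phi^{\red}(0))/s$ is integral.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Freeze the other variables. The difference quotients in $y_k$ have constant absolute value, at least $\delta|s_k|$. So $\Phi$ maps the disc uniformly onto a disc stable under $\p^{-1}$.

(2) We may assume that the box is nonempty. The critical point exists by Hensel's lemma. It is $F$-rational, because Newton's iteration converges to it from any $F$-point of the box. Let $\xi$ be the displacement from it. Grouping monomials, write
\[
\Phi=\Phi^{\red}+\tfrac12\,{}^t\xi\,\mathsf H(\xi)\,\xi,
\]
with $\mathsf H$ symmetric and defined over $F$. In the coordinates $y$, the $k$th row of $\mathsf H$ is divisible by $s_k$.

Let $\mathsf H_0$ be the Hessian in the variables $S$ at one fixed $F$-point of the box, and put $E=\mathsf H_0^{-1}\mathsf H-1$. It is self-adjoint for $\mathsf H_0$. In the coordinates $y$ it has norm less than $\delta^2$ and Lipschitz constant at most $\delta^{-1}$. So $\xi\mapsto(1+E(\xi))^{1/2}\xi$ differs from the identity by a strict contraction. It is thus a measure-preserving bijection of the lattice $\Lambda$ of displacements, and it turns $\mathsf H$ into $\mathsf H_0$.

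Hence $\Gamma=\int_\Lambda\psi(\frac12{}^t\xi\,\mathsf H_0\,\xi)\,d\xi$. Squaring, and writing $\Lambda^\perp$ for the dual lattice, we get in the coordinates $x$
\[
|\Gamma|^2\le\mathrm{vol}(\Lambda)\,\mathrm{vol}(\mathsf H_0^{-1}\Lambda^\perp)=|\det\mathsf H_0|^{-1}\le\delta^{-1}\prod_{k\in S}|\eta_k|^2|s_k|^{-1}.
\]

(3) Recenter so that the critical point $y'(y'')$ vanishes at $y''=0$. We have $\Phi(y',y'')\equiv\Phi(y',0)\pmod s$. By \eqref{H}, the gradient of $\Phi(y',0)$ is an invertible integral matrix times the vector $(s_ky_k)_{k\in S}$. So $s_ky_k(y'')\equiv0\pmod s$. Every nonconstant term of $\Phi(y',0)$ is divisible by some $s_ky_k$, and the claim follows.
\end{proof}

\begin{lemma}\label{vdc}
Let $o\ge2$, $p>\max(o,3)$ and $|s|\ge1$. Suppose that $(\Phi-\Phi(0))/s$ is integral, and that its reduction has order exactly $o$. If $N=1$, or if $N=2$ and $o=3$, then
\[
\int_{|y|<1}\psi(\Phi)\ \ll_o\ |s|^{-1/o}\prod|\eta_k|.
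\]
\end{lemma}
\begin{proof}
Let $N=1$. For a subdisc $D=x_0+b\cO$, put $M(D)=\max_{j\ge1}|\Phi^{(j)}(x_0)b^j/j!|$. The maximum is attained only for $j\le o$, and it is at least $|s||b/\eta|^o$.

If $M(D)\le q$, the integral over $D$ is at most $(o-1)|\eta||s|^{-1/o}$ in absolute value. For $M(D)\le1$ this is the trivial bound. For $M(D)=q$ it follows from Weil's bound $(o-1)q^{-1/2}|b|$ for a polynomial phase.

If $M(D)>q$, divide $D$ into $q$ discs $x_1+b\p$. By Lemma~\ref{morse}(1), such a disc contributes only if $\Phi'$ has a zero $x\in\overline F$ with $|x-x_1|<|b|$. Keep these discs and iterate. The process ends with discs having $M\le q$, whose enlargements in $\overline F$ are disjoint. There are at most $o-1$ of them, since $\Phi'$ has $o-1$ zeros with $|y|<1$.

Let $N=2$. If the reduction contains $y_1^3$ or $y_2^3$, freeze the other variable. Otherwise we may assume that its cubic part is $ay_1^2y_2+a'y_1y_2^2$ with $a\ne0$. For $0<|h|<1$, the series
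\[
\bigl(\Phi(y_1+h,y_2)-\Phi(y_1,y_2)\bigr)/(sh)
\]
is integral, and its reduction has a nondegenerate critical point at $0$. The Cauchy--Schwarz inequality and Lemma~\ref{morse}(2) give
\[
\Bigl|\int\psi(\Phi)\Bigr|^2\le|\eta_1\eta_2^2|\int_{|x|<|\eta_1|}\min\bigl(1,|sx/\eta_1|^{-1}\bigr)\,dx\le|\eta_1\eta_2|^2\,\frac{2+\log_q|s|}{|s|}.
\]
This is $O(|\eta_1\eta_2|^2|s|^{-2/3})$ with an absolute constant.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} A. Astashkevich and V. Sadov, \emph{Quantum cohomology of partial flag manifolds $F_{n_1\dots n_k}$}, Comm. Math. Phys. 170 (1995).
\bibitem{Ba} E. M. Baruch, \emph{Bessel functions for $GL(n)$ over a $p$-adic field}, in: Automorphic representations, $L$-functions and applications, de Gruyter, 2005.
\bibitem{BK} A. Berenstein and D. Kazhdan, \emph{Geometric and unipotent crystals II}, Contemp. Math. 433 (2007).
\bibitem{BM} V. Blomer and S. H. Man, \emph{Bounds for Kloosterman sums on $GL(n)$}, Math. Ann. 390 (2024).
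\bibitem{BFG} D. Bump, S. Friedberg and D. Goldfeld, \emph{Poincar\'e series and Kloosterman sums for $SL(3,\Z)$}, Acta Arith. 50 (1988).
\bibitem{CCLY} L. Cai, J. Chai, Y. Liu and M. Yang, \emph{Kloosterman sums and Pl\"ucker height zeta functions}, arXiv:2610.41332.
\bibitem{CGZ} R. Cass, M. P. Gu and E. Zelingher, \emph{Kloosterman sheaves and Bessel functions for generic principal series of finite groups}, arXiv:2608.24836.
\bibitem{Ch} C. H. Chow, \emph{The $D_\hbar$-module mirror conjecture for flag varieties}, arXiv:2311.15523.
\bibitem{CF} I. Ciocan-Fontanine, \emph{On quantum cohomology rings of partial flag varieties}, Duke Math. J. 98 (1999).
\bibitem{Cl} R. Cluckers, \emph{Analytic van der Corput lemma for $p$-adic and $\F_q((t))$ oscillatory integrals, singular Fourier transforms, and restriction theorems}, Expo. Math. 29 (2011).
\bibitem{DF} R. D\k{a}browski and B. Fisher, \emph{A stationary phase formula for exponential sums over $\Z/p^m\Z$ and applications to $GL(3)$-Kloosterman sums}, Acta Arith. 80 (1997).
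\bibitem{DR} R. D\k{a}browski and M. Reeder, \emph{Kloosterman sets in reductive groups}, J. Number Theory 73 (1998).
\bibitem{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem{Fr} S. Friedberg, \emph{Poincar\'e series for $GL(n)$: Fourier expansion, Kloosterman sums, and algebreo-geometric estimates}, Math. Z. 196 (1987).
\bibitem{GL} S. Gaussent and P. Littelmann, \emph{LS galleries, the path model, and MV cycles}, Duke Math. J. 127 (2005).
\bibitem{JY} H. Jacquet and Y. Ye, \emph{Distinguished representations and quadratic base change for $GL(3)$}, Trans. Amer. Math. Soc. 348 (1996).
\bibitem{Ka} N. Katz, \emph{Sommes exponentielles}, Ast\'erisque 79 (1980).
\bibitem{Ko1} B. Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. 74 (1961).
\bibitem{Ko2} B. Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. 48 (1978).
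\bibitem{LT} T. Lam and N. Templier, \emph{The mirror conjecture for minuscule flag varieties}, Duke Math. J. 173 (2024); arXiv:1705.00758.
\bibitem{LRYZ} C. Li, K. Rietsch, M. Yang and C. Zhang, \emph{A Pl\"ucker coordinate mirror for partial flag varieties and quantum Schubert calculus}, arXiv:2401.15640.
\bibitem{Li} J. Linn, \emph{Bounds for Kloosterman sums for $GL_n$}, arXiv:2412.04976.
\bibitem{Mi} X. Miao, \emph{Bessel functions and Kloosterman integrals on $GL(n)$}, arXiv:2208.01016.
\bibitem{NR} K. Nelsen and A. Ram, \emph{Kostka--Foulkes polynomials and Macdonald spherical functions}, Surveys in Combinatorics 2003.
\bibitem{PS} N. Perrin and M. Smirnov, \emph{On the big quantum cohomology of coadjoint varieties}, preprint, 2021.
\bibitem{Re} M. Reeder, \emph{$p$-adic Whittaker functions and vector bundles on flag manifolds}, Compositio Math. 85 (1993).
\bibitem{Ri} K. Rietsch, \emph{A mirror symmetric construction of $qH^*_T(G/P)_{(q)}$}, Adv. Math. 217 (2008).
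\bibitem{Ro} F. Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, Lecture Notes in Math. 466 (1975).
\bibitem{Sh} T. Shintani, \emph{On an explicit formula for class-1 ``Whittaker functions'' on $GL_n$ over $P$-adic fields}, Proc. Japan Acad. 52 (1976).
\bibitem{Sk} S. Skryabin, appendix to A. Premet, \emph{Special transverse slices and their enveloping algebras}, Adv. Math. 170 (2002).
\bibitem{St} R. Steinberg, \emph{Lectures on Chevalley groups}, Yale University, 1968.
\bibitem{Ste} G. Stevens, \emph{Poincar\'e series on $GL(r)$ and Kloostermann sums}, Math. Ann. 277 (1987).
\end{thebibliography}
\end{document}
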